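\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}

\begin{document}
\title[The fractional thin-film equation with a free boundary]{The fractional thin-film equation with a free boundary: existence, uniqueness, and regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fractional thin-film equation $\partial_tu=\nabla\cdot(u\nabla(-\Delta)^su)$, $0<s<1$, is degenerate, nonlocal, and of order $2+2s$. Weak solutions and self-similar solutions are known, but uniqueness and the regularity of the free boundary have been open. We prove that the free-boundary problem with zero contact angle has a classical solution for a short time, for non-degenerate droplets of arbitrary smooth shape in every dimension. The free boundary is analytic in space and time for $t>0$, and every energy-dissipating weak solution with the same data equals the classical one. Near the self-similar profile the solution is global. Short-time existence, $C^\infty$ smoothing, and uniqueness are also proved for $-1<s<0$ in dimensions $d\ge2$, which is the porous-medium equation with fractional pressure.
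\end{abstract}
\maketitle

\section{The setting}
\subsection{Formulation as a free-boundary problem}
This paper is about non-negative solutions of
\begin{equation}\label{eq}
\partial_tu=\nabla\cdot(u\nabla p),\qquad p=(-\Delta)^su\qquad\text{in }(0,T)\times\R^d .
\end{equation}
For $s=0$ this is a porous-medium equation, and for $s=1$ it is the thin-film equation with linear mobility. Our standing assumption is that
\[
0<s<1\text{ and }d\ge1,\qquad\text{or}\qquad -1<s<0\text{ and }d\ge2 .
\]
The first case is the fractional thin-film equation. The second is the model of Caffarelli and V\'azquez \cite{CV}.

Set $a:=1+s$ and $\Omega_t:=\{u(t)>0\}$. We look for solutions $u=g_+^a$ with
\begin{subequations}\label{fbp}
\begin{align}
\partial_tg&=R:=\nabla g\cdot\nabla p+a^{-1}g\Delta p&&\text{in }\Omega_t,\\
g&=0,\qquad\nabla g\ne0&&\text{on }\partial\Omega_t .
\end{align}
\end{subequations}
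The free boundary $\partial\Omega_t$ then moves with velocity $-\nabla p$. The exponent $a$ is that of the self-similar solutions. For $s>0$ it implies $u/\operatorname{dist}(\cdot,\partial\Omega_t)^s=0$ at the free boundary, which is the fractional form of a zero contact angle.

\subsection{Weak solutions}
Equations of fractional thin-film type were introduced by Imbert and Mellet \cite{IM} as models for hydraulic fractures. Weak solutions on bounded domains, with the spectral fractional Laplacian, were studied further by Tarhini \cite{Ta} and by De Nitti, Lisini, Segatti, and Taranets \cite{DLST}. For \eqref{eq} with $s>0$, Segatti and V\'azquez \cite{SV} constructed weak solutions and the self-similar solution, and Lisini \cite{Li} gave a gradient-flow construction. These works leave uniqueness and the regularity of the free boundary open.

For $s<0$, existence and finite propagation are due to Caffarelli and V\'azquez \cite{CV}, H\"older continuity to Caffarelli, Soria, and V\'azquez \cite{CSV}, and the explicit self-similar solution to Biler, Imbert, and Karch \cite{BIK}. Biler, Karch, and Monneau \cite{BKM} proved uniqueness for $d=1$. Uniqueness for $d\ge2$ is posed as a problem in \cite{CSV}.

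We use the following energy class. Write
\[
E(f):=\tfrac12\|f\|_{\dot H^s}^2,\qquad Q_U(f):=\int fU\cdot\nabla(-\Delta)^sf\,dx .
\]
For $U\in C_c^2(\R^d;\R^d)$ the form $Q_U$ extends from test functions to $L^1\cap\dot H^s$, by \eqref{Qbound} below.

\begin{definition}\label{def:weak}
A weak solution on $[0,T]$ is a weakly continuous curve of functions $0\le u(t)\in L^1(\R^d)$ of constant mass, for which there is a vector field $\xi\in L^2((0,T)\times\R^d)$ such that
\begin{enumerate}
\item[(i)] $\partial_tu+\nabla\cdot(\sqrt u\,\xi)=0$ in the sense of distributions;
\item[(ii)] $\int\sqrt u\,\xi\cdot\nabla\varphi\,dx=-Q_{\nabla\varphi}(u)$ for a.e.\ $t$ and all $\varphi\in C_c^\infty(\R^d)$;
\item[(iii)] $E(u(t))+\int_0^t\!\int|\xi|^2\le E(u(0))<\infty$ for a.e.\ $t$.
\end{enumerate}
\end{definition}
Formally $\xi=-\sqrt u\,\nabla p$. Nothing is assumed about the support of $u$.

\subsection{Well-posedness and classical solutions}
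The local equations have a developed theory of smooth free boundaries. For $s=0$ see Angenent \cite{An}, Daskalopoulos and Hamilton \cite{DH}, and Koch \cite{Ko}. For $s=1$ see Giacomelli, Kn\"upfer, and Otto \cite{GKO}, John \cite{Jo}, and Seis \cite{Sei}. We know of no such result for $0<s<1$.

For $s<0$, Choi and Jeong \cite{CJ} constructed solutions that are smooth on all of $\R^d$. The weak--strong principles of Duerinckx \cite{Du} and Serfaty \cite{Ser} need a velocity that is Lipschitz on $\R^d$. The recent extension by Jiang, Qiao, Wu, and Zhang \cite{JQWZ} needs $u\in B^{2a}_{\infty,q}$. None of these results applies to \eqref{fbp}, where $u$ is only $C^a$ across the free boundary.

Our strategy comes from the work of Gnann and Petrache \cite{GP} on the Navier-slip thin-film equation. They fix the domain by a von Mises transform and start from a coercivity estimate in a weak weighted norm. They then commute operators through the equation and absorb the remnant terms by large multiples of other estimates in a hierarchy. The new difficulty here is the nonlocal pressure. We show that its commutator with a degenerate second-order operator involves only derivatives tangent to the free boundary (Lemma~\ref{lem:P}). This makes a hierarchy possible.

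\subsection{The von Mises transform and the nonlinear Cauchy problem}
A \emph{profile} is a function $w\in C^\infty(\R^d)$ that equals a negative constant outside a compact set, with $\Omega:=\{w>0\}\ne\emptyset$ and $\nabla w\neq0$ on $\{w=0\}$. On $\Ob$ set
\[
\theta:=(w+|\nabla w|^2)^{-1},\qquad N:=-\theta\nabla w,\qquad\text{so that}\quad\theta w-N\cdot\nabla w=1 .
\]
A function $v$ that is small in $C^1(\Ob)$ defines a diffeomorphism $X$ and a function $g$ on $X(\Ob)$ by
\begin{equation}\label{mises}
X:=\mathrm{id}+vN,\qquad g\circ X:=wh,\qquad h:=e^{\theta v}.
\end{equation}
Let $u[v]$ be $g^a$, extended by zero. It is useful to allow a pressure $p=(-\Delta)^su+\Phi$ with a fixed polynomial $\Phi$. Differentiating \eqref{mises} in time shows that \eqref{fbp} is equivalent to
\begin{equation}\label{cauchy}
\partial_tv=F(v):=\frac{R\circ X}{\omega},\qquad\omega:=\theta wh-N\cdot(\nabla g)\circ X .
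\end{equation}
Note that $\omega=1$ for $v=0$. No boundary condition is imposed on $v$.

\section{Main results and outline}
\subsection{Norms}
Let $d\mu:=w^sdx$ on $\Omega$, and let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(\mu)$. The closure of the form $\int w^a|\nabla\varphi|^2dx$ on $C^\infty(\Ob)$ defines the self-adjoint operator
\[
B_0=-w^{-s}\nabla\cdot(w^a\nabla\,\cdot\,)=-w\Delta-a\nabla w\cdot\nabla .
\]
Set $B:=1+B_0$ and $\|\varphi\|_m:=\|B^m\varphi\|_{L^2(\mu)}$ for $m\in\R$, and let $\cH^m$ be the corresponding Hilbert space. An operator \emph{has order $r$} if it is bounded from $\cH^{m+r}$ to $\cH^m$ for all $m\in\R$. We write $m_j:=j+\frac s2$. Smallness is measured in $\cH^k$, where $k=m_{j_*}$ for a large integer $j_*=j_*(d,s)$.

\subsection{Main results}
\begin{theorem}[Existence, uniqueness, and regularity]\label{th:main}
There is $n=n(d,s)\in\N$ such that for every profile $w$ there are $\varepsilon,T>0$ with the following property. Let $u_0=(g_0)_+^{1+s}$, where $\|g_0-w\|_{C^n(\R^d)}\le\varepsilon$.
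\begin{enumerate}
\item[(i)] Equation \eqref{eq} has a weak solution $u=g_+^{1+s}$ on $[0,T]$ with $u(0)=u_0$ that satisfies \eqref{fbp}. Its free boundary $\Gamma:=\{(t,x):0<t\le T,\ x\in\partial\Omega_t\}$ is a $C^\infty$ hypersurface, and $g$ and $p$ are $C^\infty$ on $\{0<t\le T,\ x\in\overline{\Omega_t}\}$. If $g_0\in C^\infty$, this holds up to $t=0$.
\item[(ii)] Every weak solution with initial value $u_0$ equals $u$ on $[0,T]$.
\item[(iii)] If $s>0$, then $\Gamma$ is real-analytic.
\end{enumerate}
\end{theorem}
The choice $g_0=w$ is allowed. So all smooth non-degenerate data are covered, without any smallness, convexity, or symmetry assumption.

Now let $s>0$ and let $w=\frac12(1-|x|^2)$ on the unit ball $\Omega$. By Dyda's formula \cite{Dy}, $(-\Delta)^sw_+^a=\mathrm{const}-\frac\kappa2|x|^2$ in $\Omega$ for some $\kappa>0$. The self-similar solution of \cite{SV} is
\[
\varrho^{-d}w_+^a(x/\varrho),\qquad\varrho(t):=\big(1+(d+2a)\kappa t\big)^{1/(d+2a)} .
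\]

\begin{theorem}[Global solutions]\label{th:global}
For this profile and $0<s<1$, let $u_0$ be as in Theorem~\ref{th:main}, with $\varepsilon$ small and $\int u_0=\int w_+^a$. Then (i)--(iii) hold for every $T<\infty$. Moreover $u(t,x)=\varrho^{-d}u[v(t)](x/\varrho)$, and there is $\gamma>0$ such that $\|v(t)\|_{C^l(\Ob)}\le C_lt^{-\gamma}$ for all $l\in\N$ and $t\ge1$.
\end{theorem}
We do not optimize $n$ or $\gamma$, and we claim nothing beyond the first singularity of a solution.

\subsection{Transformation of the data}\label{sec:data}
Since $\theta w-N\cdot\nabla w=1$, the implicit function theorem gives $v_0$ with $g_0(x+v_0N)=we^{\theta v_0}$ and $\|v_0\|_{C^n}\lesssim\varepsilon$. Then $u_0=u[v_0]$. If $n\ge2k+2$, Lemma~\ref{lem:norms} below gives $\|v_0\|_k\lesssim\varepsilon$. It therefore suffices to treat data $u[v_0]$ with $\|v_0\|_k$ small.

\subsection{Outline}
In \S\ref{sec:lin} we show that the pressure operator has order $s$ on the scale $\cH^m$ and build the hierarchy of coercivity estimates. In \S\ref{sec:struct} we find that $F'(v)$ is an operator of order $a$ plus a vector field tangent to $\partial\Omega$. In \S\ref{sec:est} this is turned into an estimate for $F$ without loss of derivatives. The theorems are proved in \S\ref{sec:exist}--\S\ref{sec:global}.

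\subsection{Notation}
We write $f\lesssim g$ if $f\le Cg$, and $f\sim g$ if also $g\lesssim f$. Constants may depend on $d$, $s$, $w$, $\Phi$, and the indices of the norms. They never depend on $v$, $\varphi$, or the frequency $\lambda$. Test functions $\varphi,\psi$ lie in $C^\infty(\Ob)$, and $w^s\varphi$ is extended by zero.

\section{Linear theory}\label{sec:lin}
\subsection{Norms and their properties}
The following lemma is proved in Appendix~\ref{app}.
\begin{lemma}\label{lem:norms}
\textup{(i)} We have $\bigcap_m\cH^m=C^\infty(\Ob)$, and for $m\in\N_0$
\[
\|\varphi\|_m\sim[\varphi]_m:=\sum_{j=0}^m\ \sum_{|\alpha|\le m+j}\|w^j\partial^\alpha\varphi\|_0 .
\]
\textup{(ii)} We have $\|\varphi\|_{s/2}\sim\|w^s\varphi\|_{H^s(\R^d)}$.
\end{lemma}
Since $L^2(\mu)\subset L^1(\Omega)$, it follows that $\cH^d\subset W^{d,1}(\Omega)\subset C(\Ob)$. Hence $B^{-d}$ is Hilbert--Schmidt. So $B$ has an orthonormal basis of smooth eigenfunctions $e_i$, with eigenvalues $\beta_i\ge1$ and $\sum_i\beta_i^{-2d}<\infty$.

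\subsection{Commutators}
Define
\[
Z_0:=wN\cdot\nabla,\qquad Z_i:=\partial_i+(\partial_iw)N\cdot\nabla\quad(1\le i\le d),\qquad Z_{d+1}:=1,
\]
and let $\cZ$ be the set of their combinations with coefficients in $C^\infty(\Ob)$. The fields $Z_0,\dots,Z_d$ are tangent to $\partial\Omega$. Conversely, every smooth tangent field $b\cdot\nabla$ lies in $\cZ$, because
\begin{equation}\label{tangent}
b\cdot\nabla=\sum_{i=1}^db_iZ_i-\frac{b\cdot\nabla w}{w}Z_0 .
\end{equation}
The adjoint of $Z=b\cdot\nabla$ is $-Z-\operatorname{div}_\mu Z$, where $\operatorname{div}_\mu Z=w^{-s}\nabla\cdot(w^sb)$ is smooth.

Let $\cE$ be the set of operators $w^{-s}\nabla\cdot(w^aG\nabla\,\cdot\,)+Z$, with $G$ a smooth symmetric matrix and $Z\in\cZ$. Equivalently, $\cE$ consists of those operators $wG:\nabla^2+f\cdot\nabla+f_0$ with smooth coefficients that preserve $w^{-s}C^\infty(\Ob)$. Indeed, both conditions say that $f\cdot\nabla w=aG\nabla w\cdot\nabla w$ on $\partial\Omega$.

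The operator $D_*:=w(N\cdot\nabla)^2-aN\cdot\nabla$ and the operators $w\partial_iZ_j$ belong to $\cE$. Substituting $\partial_i=Z_i-(\partial_iw)N\cdot\nabla$ gives
\begin{equation}\label{gen}
w^{-s}\nabla\cdot(w^aG\nabla\,\cdot\,)=(G\nabla w\cdot\nabla w)D_*+\sum f_{ij}\,w\partial_iZ_j+\sum f_jZ_j,
\end{equation}
where $f_{ij},f_j$ are linear in $G$ and $\nabla G$ with smooth coefficients.

\begin{lemma}\label{lem:E}
Operators in $\cE$ have order $1$. Moreover $[\cZ,\cE]\subset\cE$ and $[B,\cE]\subset\sum_{j=0}^{d+1}\cE Z_j$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:norms} gives the bound $\cH^{m+1}\to\cH^m$ for $m\in\N_0$. Since $\cE$ is closed under adjoints, duality and interpolation give all $m$. The first inclusion follows from the second description of $\cE$, because $\cZ$ preserves $wC^\infty(\Ob)$ and $w^{-s}C^\infty(\Ob)$. It implies $\cZ\cE\subset\sum\cE Z_j$. The second inclusion now follows from \eqref{gen}, from $[D_*,f]\in\cZ$ for smooth $f$, and from the identities
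\[
[fD_*,\tilde fD_*]=f[D_*,\tilde f]D_*-\tilde f[D_*,f]D_*,\qquad[D,YZ]=[D,Y]Z+Y[D,Z].\qedhere
\]
\end{proof}

We turn to the nonlocal operators. Let $\cK$ be the set of smooth functions $c(x,y,z)$ on $\Ob\times\Ob\times(\R^d\setminus\{0\})$ that are even and homogeneous of degree $-d-2s$ in $z$. Their $C^l$ norms are taken on $|z|=1$. Each $c$ extends uniquely to an even homogeneous distribution in $z\in\R^d$ \cite[Theorems~3.2.3 and 3.2.4]{Ho}. With this extension we define
\[
P[c]\varphi(x):=\int_\Omega c(x,y,x-y)\varphi(y)\,d\mu(y),\qquad x\in\Omega .
\]
The kernel of $(-\Delta)^s$ is $K(z)=c_s|z|^{-d-2s}$, where $sc_s<0$. We set $A:=P[K]$, so that $A\varphi=(-\Delta)^s(w^s\varphi)$ in $\Omega$.

We use H\"ormander's transmission theorem (\cite[Theorem~18.2.18]{Ho}; see Grubb \cite[Proposition~1]{Gr}) in the following form. Let $P$ be a classical pseudodifferential operator of order $2s$ whose homogeneous symbols satisfy $p_j(x,-\xi)=(-1)^jp_j(x,\xi)$. Then $P(w^s\varphi)|_\Omega\in C^\infty(\Ob)$ for all $\varphi\in C^\infty(\Ob)$.

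\begin{lemma}\label{lem:P}
Let $c\in\cK$ and $Z\in\cZ$.
\begin{enumerate}
\item[(i)] $P[c]$ preserves $C^\infty(\Ob)$, and
\[
[Z,P[c]]=P[c'],\qquad[B,P[c]]=\sum_{j=0}^{d+1}P[c_j]Z_j .
\]
Here $c',c_j\in\cK$ arise from $c$ by fixed linear differential operators with smooth coefficients.
\item[(ii)] $P[c]$ has order $s$. Its norm from $\cH^{m+s}$ to $\cH^m$ is $\lesssim\|c\|_{C^l}$ for some $l=l(m,d,s)$.
\item[(iii)] $A$ is symmetric, $\langle A\varphi,\varphi\rangle\sim\|\varphi\|_{s/2}^2$, and $[B,A]$ has order $s$. If $w$ is a quadratic polynomial on $\Omega$, then $[B,A]=0$.
\end{enumerate}
\end{lemma}
The last statement reflects the fact, found by Dyda, Kuznetsov, and Kwa\'snicki \cite{DKK}, that on a ball $A$ is diagonalized by Jacobi polynomials.

\begin{proof}
\emph{Step 1: smoothness and a basic bound.} Extend $c$ smoothly, with compact support in $(x,y)$. Its Fourier transform in $z$ is even and homogeneous of degree $2s$. So $c(x,y,x-y)$ is the kernel of an operator $P$ to which the transmission theorem applies, and $P[c]$ preserves $C^\infty(\Ob)$.

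Expanding $c$ in a Fourier series in $(x,y)$ shows that $P:H^s(\R^d)\to H^{-s}(\R^d)$ has norm $\lesssim\|c\|_{C^l}$, with $l=l(d)$. The function $w^s\psi$ is a limit in $H^s\cap L^1$ of functions in $C_c^\infty(\Omega)$. Hence $\langle P[c]\varphi,\psi\rangle$ is the duality pairing of $P(w^s\varphi)$ and $w^s\psi$, and Lemma~\ref{lem:norms}(ii) gives
\begin{equation}\label{Pbase}
\|P[c]\varphi\|_{-s/2}\lesssim\|c\|_{C^l}\|\varphi\|_{s/2}.
\end{equation}
For the same reason the adjoint of $P[c]$ is $P[c(y,x,z)]$, and $\langle A\varphi,\varphi\rangle=\|w^s\varphi\|_{\dot H^s}^2$. This is comparable to $\|\varphi\|_{s/2}^2$, because $w^s\varphi$ is supported in $\Ob$ and $2s>-d$.

\emph{Step 2: commutators.} Let $\mathsf k(x,y):=c(x,y,x-y)$. We compute in the sense of distributions with $x$ in a compact subset of $\Omega$. Then $\mathsf k$ is smooth near $y\in\partial\Omega$, and moving $B$ or a tangent field from $\varphi$ to $\mathsf k$ produces no boundary term.

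Write $\equiv$ for equality up to kernels from $\cK$. On $c$, the derivatives $\partial_x$ and $\partial_y$ of $\mathsf k$ act as $\partial_x+\partial_z$ and $\partial_y-\partial_z$. Multiplication by $x-y$ acts as multiplication by $z$. For $Z=b\cdot\nabla$, the kernel of $[Z,P[c]]$ is therefore
\[
(Z_x+Z_y)\mathsf k+(\operatorname{div}_\mu Z)(y)\,\mathsf k\equiv(b(x)-b(y))\cdot\nabla_zc\equiv0 .
\]
The kernel of $[B,P[c]]$ is $(B_x-B_y)\mathsf k$. With $\mathsf n:=\nabla w(y)$, Taylor's formula gives
\begin{align}
(B_y-B_x)\mathsf k&\equiv(w(x)-w(y))\Delta_zc+a(\nabla w(x)+\nabla w(y))\cdot\nabla_zc+2\big(w(x)\nabla_x+w(y)\nabla_y\big)\cdot\nabla_zc\label{comm1}\\
&\equiv(\mathsf n\cdot z)\Delta_zc+2a\,\mathsf n\cdot\nabla_zc+2w(y)(\nabla_x+\nabla_y)\cdot\nabla_zc .\notag
\end{align}
Euler's relation reads $(z\cdot\nabla_z)\nabla_zc=-(d+2s+1)\nabla_zc$. Since $2a=2+2s$, it yields
\begin{equation}\label{euler}
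(\mathsf n\cdot z)\Delta_zc+2a\,\mathsf n\cdot\nabla_zc=\sum_{i,j}\big(\mathsf n_i\partial_{z_j}-\mathsf n_j\partial_{z_i}\big)\big(z_i\partial_{z_j}c\big).
\end{equation}
Here $z_i\partial_{z_j}c\in\cK$, and on $\cK$ the derivative $\partial_z$ may be replaced, up to $\equiv$, by minus the $y$-derivative of the kernel. So, up to $\equiv$, the kernel $(B_y-B_x)\mathsf k$ is a sum of the tangent fields $(\partial_iw)\partial_j-(\partial_jw)\partial_i$ and $w\partial_i$, applied in $y$ to kernels from $\cK$. Integration by parts and \eqref{tangent} prove (i).

\emph{Step 3: conclusion.} Starting from \eqref{Pbase}, part (i) and Lemma~\ref{lem:E} give by induction the bound $\cH^{j+s/2}\to\cH^{j-s/2}$ for $j\in\N_0$. Duality and interpolation give (ii).

For $c=K$ there is no dependence on $(x,y)$, and \eqref{euler} vanishes because $z_i\partial_jK$ is symmetric in $i,j$. So $[B,A]=P[c_{d+1}]$ has order $s$. Moreover, \eqref{comm1} is then an equality. If $w$ is quadratic, $w(x)-w(y)=\bar{\mathsf n}\cdot z$ with $\bar{\mathsf n}=\frac12(\nabla w(x)+\nabla w(y))$. So \eqref{comm1} vanishes, by \eqref{euler} with $\bar{\mathsf n}$ in place of $\mathsf n$.
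\end{proof}

\subsection{Coercivity}
The basic inner product is $(\varphi,\psi)_0:=\langle A\varphi,\psi\rangle$. It is equivalent to that of $\cH^{m_0}$.

\begin{lemma}\label{lem:base}
There are $c,C>0$ and $l=l(d)$ such that
\begin{align}
(B_0A\varphi,\varphi)_0&\ge c\|\varphi\|^2_{m_0+a/2}-C\|\varphi\|^2_{m_0},\label{b1}\\
(B^2\varphi,\varphi)_0&\ge c\|\varphi\|^2_{m_0+1}-C\|\varphi\|^2_{m_0},\label{b2}\\
|(fZ_j\varphi,\varphi)_0|&\le C\|f\|_{C^l}\|\varphi\|^2_{m_0}\qquad(0\le j\le d+1).\label{b3}
\end{align}
\end{lemma}
\begin{proof}
Since $0<\frac a2<1$, we have
\[
[A,B^{a/2}]=c_a\int_0^\infty\tau^{a/2}(B+\tau)^{-1}[A,B](B+\tau)^{-1}d\tau ,
\]
and this operator has order $s$. By Lemma~\ref{lem:P}(iii) and $\frac a2-\frac s2=\frac12$,
\[
\|\varphi\|_{m_0+a/2}\lesssim\|AB^{a/2}\varphi\|_{-s/2}\lesssim\|A\varphi\|_{1/2}+\|\varphi\|_{m_0}.
\]
On the other hand $(B_0A\varphi,\varphi)_0=\|A\varphi\|_{1/2}^2-\|A\varphi\|_0^2$, and $\|A\varphi\|_0\lesssim\|\varphi\|_s$ with $s<m_0+\frac a2$. Interpolation gives \eqref{b1}.

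Estimate \eqref{b2} follows from $(B^2\varphi,\varphi)_0=(B\varphi,B\varphi)_0+\langle B\varphi,[B,A]\varphi\rangle$. For a tangent field $Z$ we have $2(Z\varphi,\varphi)_0=-\langle([Z,A]+(\operatorname{div}_\mu Z)A)\varphi,\varphi\rangle$. So \eqref{b3} follows from \eqref{Pbase} and the kernel of $[Z,A]$ computed above. For $j=d+1$ it follows directly from \eqref{Pbase}.
\end{proof}

\subsection{Higher regularity}
Let $0<r\le2$. We call a set of linear operators $M$ on $C^\infty(\Ob)$ \emph{$r$-admissible} if the following estimates hold uniformly in $M$, the last two for every $m\in\{m_0,m_1,\dots\}$:
\begin{subequations}\label{adm}
\begin{align}
(M\varphi,\varphi)_0&\le-c\|\varphi\|_{m_0+r/2}^2+C\|\varphi\|_{m_0}^2,\label{adm1}\\
\|[Z_i,M]\varphi\|_{m-r/2}&\lesssim\|\varphi\|_{m+1}\qquad(0\le i\le d),\label{adm2}\\
\|[B,M]\varphi\|_{m-r/2}&\lesssim\textstyle\sum_{i=0}^d\|Z_i\varphi\|_{m+r/2}+\|\varphi\|_{m+1}.\label{adm3}
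\end{align}
\end{subequations}
For instance, $\{-B^2\}$ is $2$-admissible by \eqref{b2} and Lemma~\ref{lem:E}. Given constants $\Lambda_j\ge1$, define
\[
(\varphi,\psi)_{j+1}:=(B\varphi,B\psi)_j+\Lambda_j\sum_{i=0}^d(Z_i\varphi,Z_i\psi)_j .
\]
By induction, $(\varphi,\varphi)_j\sim\|\varphi\|_{m_j}^2$ and $|(\varphi,\psi)_j|\lesssim\|\varphi\|_{m_j-\sigma}\|\psi\|_{m_j+\sigma}$ for every $\sigma\in\R$.

\begin{proposition}\label{prop:hier}
Given finitely many admissible sets, the $\Lambda_j$ can be chosen so that for each set, with its own $r$, and for all $j\in\N_0$,
\[
(M\varphi,\varphi)_j\le-c_j\|\varphi\|^2_{m_j+r/2}+C_j\|\varphi\|^2_{m_j}\qquad\text{with }c_j>0 .
\]
\end{proposition}
\begin{proof}
Assume the estimate at level $j$. Put
\[
\mathsf x:=\|B\varphi\|_{m_j+r/2},\qquad\mathsf y^2:=\sum_{i=0}^d\|Z_i\varphi\|^2_{m_j+r/2},\qquad\mathsf z:=\|\varphi\|_{m_j+1}.
\]
Commute $M$ with $B$ and $Z_i$, and apply the level-$j$ estimate to $B\varphi$ and $Z_i\varphi$. By \eqref{adm2} and \eqref{adm3},
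\[
(M\varphi,\varphi)_{j+1}\le-c_j\mathsf x^2-\Lambda_jc_j\mathsf y^2+C\mathsf x(\mathsf y+\mathsf z)+C\Lambda_j(\mathsf y\mathsf z+\mathsf z^2),
\]
with $C$ independent of $\Lambda_j$. For large $\Lambda_j$ the remnant $C\mathsf{xy}$ is absorbed. Young's inequality then leaves $-\frac12c_j\mathsf x^2+C_{j+1}\mathsf z^2$.
\end{proof}

\section{Nonlinear theory}
\subsection{The structure of the nonlinearity}\label{sec:struct}
Lemma~\ref{lem:S} below provides a linear map $\cD:C^\infty(\Ob)\to C^\infty(\Ob\times\Ob;\R^d)$ with
\begin{equation}\label{had}
f(x)-f(y)=\cD f(x,y)\cdot(x-y),\qquad\|\cD f\|_{C^l}\lesssim\|f\|_{C^{l+1}} .
\end{equation}
For smooth $v$ that is small in $C^1$, set $J:=\det DX$ and
\[
K_v(x,y,z):=K\big(z+\cD(vN)(x,y)z\big)\in\cK .
\]
Then $K(X(x)-X(y))=K_v(x,y,x-y)$ as distributions. This is clear for $s<0$. It follows for $0<s<1$ by analytic continuation, since even homogeneous distributions of degree $-d-2s$ depend holomorphically on $s\in\mathbb C\setminus\N_0$. Consequently
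\begin{equation}\label{pressure}
p\circ X=P[K_v\cdot(h^aJ)(y)]\,w+\Phi\circ X .
\end{equation}
By Lemma~\ref{lem:P}, the maps $v\mapsto p\circ X$ and $F$ are smooth in the topology of $C^\infty(\Ob)$. For each $l$ they extend to continuously differentiable maps from $C^{l'}$ to $C^l$, for some $l'=l'(l,d,s)$. We take $k$ so large that $F$ is continuous from a ball of $\cH^{k-1}$ to $C(\Ob)$.

We call a function of $x$, of $(x,y)$, or of $(x,y,z)$ a \emph{coefficient} if it arises from $v$ by finitely many of the following operations: composition with smooth functions (which may depend on $x$, $y$, and $z\in S^{d-1}$), differentiation, the map $\cD$, and the map $c\mapsto P[c]w$.

\begin{lemma}\label{lem:struct}
There are finitely many fixed $D_i\in\cE$, and coefficients $c_i(v)\in\cK$ and $b_j(v)\in C^\infty(\Ob)$, such that
\begin{equation}\label{Fprime}
F'(v)=\sum_iD_iP[c_i(v)]+\sum_{j=0}^{d+1}b_j(v)Z_j .
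\end{equation}
Moreover $F'(0)+B_0A\in\cZ$. If $p$ is constant in $\Omega$ for $v=0$, then $F(0)=0$ and $F'(0)=-B_0A$.
\end{lemma}
\begin{proof}
A dot denotes the derivative in the direction $\varphi$ at a fixed point of $X(\Omega)$. From \eqref{mises} and \eqref{fbp} we get $\dot g\circ X=\omega\varphi$, $\dot p=a(-\Delta)^s(g^s\dot g)$, and
\begin{align*}
\dot R&=a^{-1}g^{-s}\nabla\cdot(g^a\nabla\dot p)+\nabla p\cdot\nabla\dot g+a^{-1}\dot g\Delta p,\\
\omega F'(v)\varphi&=\dot R\circ X+\varphi\,N\cdot(\nabla R)\circ X-F\,\omega'(v)\varphi,\\
\omega'(v)\varphi&=\theta^2wh\varphi-N\cdot(\nabla\dot g)\circ X-\varphi\,N\cdot\big((\nabla^2g)\circ X\big)N .
\end{align*}
The term containing $\dot p$ contributes to $F'(v)\varphi$ the expression
\[
(\omega h^sJ)^{-1}w^{-s}\nabla\cdot\big(w^aG\nabla P[c]\varphi\big),\qquad G=h^aJ\,DX^{-1}DX^{-T},\quad c=K_v\cdot(\omega h^sJ)(y).
\]
For $v=0$ this is $-B_0A\varphi$. In general we apply \eqref{gen} and use Leibniz' rule to move all factors that depend on $v$ to the right, into the kernel. The commutators that arise are again combinations of $w\partial_i$ and $Z_j$. This gives the first sum in \eqref{Fprime}.

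The other terms add up to $b\cdot\nabla\varphi$ plus a coefficient times $\varphi$, where $b=DX^{-1}((\nabla p)\circ X+FN)$. Since $\omega F=R\circ X$,
\[
b\cdot\nabla(wh)=\big((\nabla p)\circ X+FN\big)\cdot(\nabla g)\circ X=wh\big(\theta F-a^{-1}(\Delta p)\circ X\big).
\]
So $b\cdot\nabla w/w$ is a coefficient, and \eqref{tangent} gives the second sum. If $\nabla p=0$, then $R=0$ and all these terms vanish.
\end{proof}

\subsection{Nonlinear estimates}\label{sec:est}
The bounds of Lemma~\ref{lem:P} cost many derivatives of $c$, and hence of $v$. To remove this loss we use the telescoping argument of Meyer \cite{Me}, with frequencies defined by $B$.

For $\lambda\ge1$ let $r_\lambda:=\lambda^{-1}(1+\lambda w)^{1/2}$. For families of functions or kernels indexed by $\lambda$, we write $f\in S_\lambda$ or $c\in S_\lambda$ if, for all multi-indices,
\[
|\partial^\alpha f|\lesssim r_\lambda^{-|\alpha|}\qquad\text{or}\qquad|\partial_x^\alpha\partial_y^\beta\partial_z^\gamma c|\lesssim r_\lambda(x)^{-|\alpha|}r_\lambda(y)^{-|\beta|}\quad\text{on }|z|=1 .
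\]
These classes increase with $\lambda$ and are closed under products and smooth compositions. Differentiation maps $S_\lambda$ into $\lambda S_\lambda$.

Let $\|\varphi\|_{m,\lambda}:=\|(B+\lambda)^m\varphi\|_0$. A family of operators $T_\lambda$ has \emph{order $r$ and size $\epsilon_\lambda$} if
\[
\|T_\lambda\varphi\|_{m,\lambda}\lesssim\epsilon_\lambda\|\varphi\|_{m+r,\lambda}\qquad\text{for all }m\in\R .
\]
A fixed operator of order $0$ has size $1$. For $m\ge0$ this follows from $\|\cdot\|_{m,\lambda}\sim\|\cdot\|_m+\lambda^m\|\cdot\|_0$, and for $m<0$ by duality. Factoring out $B^r$, we see that a fixed operator of order $r$ has size $\lambda^{\max\{-r,0\}}$.

\begin{lemma}\label{lem:S}
\begin{enumerate}
\item[(i)] If $\|f\|_m\lesssim\lambda^m$ for all $m\in\N_0$, then $f\in\lambda^{d+1}S_\lambda$.
\item[(ii)] There is a map $\cD$ as in \eqref{had} with $\cD S_\lambda\subset\lambda S_\lambda$.
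\item[(iii)] Multiplication by $f\in S_\lambda$ has order $0$ and size $\lambda$.
\item[(iv)] If $c\in\cK$ lies in $S_\lambda$, then $P[c]$ has order $s$ and size $\lambda^{6d+5}$.
\end{enumerate}
\end{lemma}
The proof is in Appendix~\ref{app}. What matters is that the powers of $\lambda$ do not depend on $m$.

\begin{proposition}\label{prop:para}
If $k$ is large enough, there is $\varepsilon_0>0$ with the following property. For every $v\in C^\infty(\Ob)$ with $\|v\|_k\le\varepsilon_0$ there is a linear operator $\cM_v$ such that $F(v)=F(0)+\cM_vv$ and
\begin{equation}\label{small}
\|(\cM_v-F'(0))\varphi\|_m\lesssim\|v\|_k\|\varphi\|_{m+\bar a}\qquad\text{for all }m\ge-1,\quad\bar a:=\max\{a,1\}.
\end{equation}
The set of all these $\cM_v$ is $a$-admissible.
\end{proposition}
\begin{proof}
\emph{Step 1: telescoping.} Let $\lambda$ run through $1,2,4,\dots$ and set $\Pi_\lambda:=1_{[\lambda,\infty)}(B)$. For $\sigma\in[0,1]$ put
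\[
v_\lambda:=(1-\Pi_\lambda)v+\sigma(\Pi_\lambda-\Pi_{2\lambda})v,\qquad v_{1/2}:=0,\qquad T_\lambda:=F'(v_\lambda)-F'(v_{\lambda/2}).
\]
Then $F(v)-F(0)=\sum_\lambda\int_0^1F'(v_\lambda)(\Pi_\lambda-\Pi_{2\lambda})v\,d\sigma$. Summation by parts shows that this equals $\cM_vv$, where
\[
\cM_v:=F'(0)+\int_0^1\sum_\lambda T_\lambda\Pi_\lambda\,d\sigma .
\]
All estimates below are uniform in $\sigma$.

\emph{Step 2: the coefficients.} We claim that for every coefficient $c$ there is $\ell$, independent of $k$, such that for $k>\ell$ and small $\varepsilon_0$
\begin{equation}\label{diff}
c(v_\lambda)-c(v_{\lambda/2})\in\|v\|_k\lambda^{\ell-k}S_\lambda .
\end{equation}
The function $v_\lambda-v_{\lambda/2}$ has spectrum in $[\lambda/2,2\lambda]$. So \eqref{diff} holds for $c(v)=v$ by Lemma~\ref{lem:S}(i).

Summing \eqref{diff} over frequencies shows that $c(v_\lambda)\in S_\lambda$ and $c(v_\lambda)=c(0)+O(\varepsilon_0)$. By the mean value theorem, \eqref{diff} is therefore preserved by smooth compositions. Differentiation and $\cD$ increase $\ell$ by one. The map $c\mapsto P[c]w$ increases $\ell$ by a fixed amount, by Lemma~\ref{lem:S}(iv) and (i), since $\|w\|_{m+s,\lambda}\lesssim\lambda^{m+1}$ for $m\ge0$. This proves the claim.

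Write $T_\lambda=L_\lambda+V_\lambda$ according to the two sums in \eqref{Fprime}. Lemmata~\ref{lem:E} and \ref{lem:P}(i) give
\[
[B,L_\lambda]=\sum_{j=0}^{d+1}L_{\lambda,j}Z_j .
\]
They also show that $L_{\lambda,j}$ and $[Z_i,L_\lambda]$ are, like $L_\lambda$, finite sums of operators $DP[c]$ with fixed $D\in\cE$ and $c$ as in \eqref{diff}. Next,
\[
[B,bZ_j]=b[B,Z_j]-2\sum_i(\partial_ib)\,w\partial_iZ_j+(B_0b)Z_j .
\]
So $V_\lambda$, $[Z_i,V_\lambda]$, and $[B,V_\lambda]$ are finite sums of operators $bD$ with fixed $D\in\cE$ and $b$ as in \eqref{diff}.

By Lemma~\ref{lem:S}, the first group of operators has order $a$ and the second has order $1$. All have size $\|v\|_k\lambda^{\ell-k}$, with a new $\ell$ independent of $k$. We fix $k$ so large that these sizes are at most $\epsilon_\lambda:=\|v\|_k\lambda^{-5}$. We also arrange that the $C^l$ norms of the coefficients of $V_\lambda$, with $l$ from \eqref{b3}, are $\lesssim\epsilon_\lambda$.

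\emph{Step 3: summation.} For $m\ge-1$ we have $\|\cdot\|_m\le2\lambda\|\cdot\|_{m,\lambda}$. On the range of $\Pi_\lambda$ the norms $\|\cdot\|_m$ and $\|\cdot\|_{m,\lambda}$ are uniformly equivalent for every $m$. Further,
\[
[Z_i,\Pi_\lambda]=(1-\Pi_\lambda)Z_i\Pi_\lambda-\Pi_\lambda Z_i(1-\Pi_\lambda),
\]
which gives $\|[Z_i,\Pi_\lambda]\varphi\|_{m+r,\lambda}\lesssim\lambda^r\|\varphi\|_{m+1}$ for $r\ge0$. So if $W_\lambda$ has order $r\in[0,2]$ and size $\epsilon_\lambda$, then for $m\ge-1$
\begin{equation}\label{sum}
\sum_\lambda\|W_\lambda\Pi_\lambda\varphi\|_m\lesssim\|v\|_k\|\varphi\|_{m+r},\qquad\sum_\lambda\|W_\lambda[Z_i,\Pi_\lambda]\varphi\|_m\lesssim\|v\|_k\|\varphi\|_{m+1}.
\end{equation}
This proves \eqref{small}. Since $B$ commutes with $\Pi_\lambda$,
\begin{align*}
[Z_i,T_\lambda\Pi_\lambda]&=[Z_i,T_\lambda]\Pi_\lambda+T_\lambda[Z_i,\Pi_\lambda],\\
[B,T_\lambda\Pi_\lambda]&=\textstyle\sum_j\big(L_{\lambda,j}\Pi_\lambda Z_j+L_{\lambda,j}[Z_j,\Pi_\lambda]\big)+[B,V_\lambda]\Pi_\lambda .
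\end{align*}
The commutators of $F'(0)$ have the same structure as those of $T_\lambda$. We apply \eqref{sum} at the indices $m_j-\frac a2\ge-\frac12$. Because $\bar a-\frac a2\le1$, this gives \eqref{adm2} and \eqref{adm3} with $r=a$.

It remains to prove \eqref{adm1}. It holds for $F'(0)$ by \eqref{b1}, \eqref{b3}, and Lemma~\ref{lem:struct}. By \eqref{sum},
\[
\sum_\lambda|(L_\lambda\Pi_\lambda\varphi,\varphi)_0|\lesssim\varepsilon_0\|\varphi\|^2_{m_0+a/2},
\]
which is absorbed if $\varepsilon_0$ is small. Finally, write $V_\lambda\Pi_\lambda=V_\lambda-V_\lambda(1-\Pi_\lambda)$. By \eqref{b3} and the bound $\|V_\lambda(1-\Pi_\lambda)\varphi\|_{m_0}\lesssim\lambda^3\epsilon_\lambda\|\varphi\|_{m_0}$, these terms contribute at most $C\|\varphi\|_{m_0}^2$ in total.
\end{proof}

We fix the inner products of Proposition~\ref{prop:hier} for the two sets $\{\cM_v\}$ and $\{-B^2\}$. For smooth $v$ with $\|v\|_k\le\varepsilon_0$, for $0\le\nu\le1$, and for all $j\in\N_0$, we obtain
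\begin{equation}\label{energy}
\big(F(v)-\nu B^2v,v\big)_j\le-c_j\|v\|^2_{m_j+a/2}+C_j\|v\|_{m_j}^2+C_j\|F(0)\|_{m_j}^2 .
\end{equation}
The number $\varepsilon_0$ does not depend on $j$.

\subsection{Existence and smoothing}\label{sec:exist}
\begin{proposition}\label{prop:exist}
There are $\varepsilon_1,T>0$ such that for $\|v_0\|_k\le\varepsilon_1$ problem \eqref{cauchy} has a solution $v\in C([0,T];\cH^{k-1})$ with $v(0)=v_0$ and $\sup_t\|v(t)\|_k\le\varepsilon_0$. It is smooth on $(0,T]\times\Ob$, and up to $t=0$ if $v_0$ is smooth. If $F(0)=0$, then $\sup_t\|v(t)\|_k\lesssim\|v_0\|_k$.
\end{proposition}
\begin{proof}
Let $v_0$ be smooth with $\|v_0\|_k\le\varepsilon_0/2$, and let $0<\nu\le1$. Consider the Galerkin approximations, in the basis $(e_i)$, of
\[
\partial_tv+\nu B^2v=F(v).
\]
While $\|v\|_k\le\varepsilon_0$, estimate \eqref{small} gives $\|F(v)\|_{m-1}\lesssim1+\|v\|_{m-1+\bar a}$ for $m\ge0$. As $\bar a<2$, interpolation yields $\frac d{dt}\|v\|_m^2\le C_{\nu,m}(1+\|v\|^2_m)$. The case $m=k$ gives a lifespan that depends on $\nu$ but not on $v_0$. The other cases give a smooth solution in the limit.

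For this solution let $y_j:=(v,v)_j$. By \eqref{energy}, $y_{j_*}'\le Cy_{j_*}+C\|F(0)\|_k^2$ uniformly in $\nu$. If $\varepsilon_1$ and $T$ are small, this keeps $\|v\|_k\le\varepsilon_0/2$, so the solution extends to $[0,T]$. Since $\|v\|_0$ is bounded, \eqref{energy} and interpolation also give
\[
y_j'\le-c_jy_j^{1+\delta_j}+C_j\qquad\text{with }\delta_j>0,\quad j\ge1 .
\]
Hence $y_j(t)\lesssim\min\{1+y_j(0),\,t^{-1/\delta_j}\}$.

For general $v_0$ we use the data $(1-\Pi_{1/\nu})v_0$ and let $\nu\to0$. The time derivatives are bounded in $\cH^{k-2}$, so a subsequence converges in $C([0,T];\cH^{k-1})$. The limit solves \eqref{cauchy} and inherits all bounds. Smoothness in $t$ follows from the equation.
\end{proof}

\subsection{Uniqueness among weak solutions}
Let $\Phi=0$ and fix a large integer $n_0=n_0(d)$. Call a solution $u=g_+^a$ of \eqref{fbp} on $[0,T]$ \emph{regular} if there are diffeomorphisms $X(t):\Ob\to\overline{\Omega_t}$ such that $X$, $g\circ X$, and $p\circ X$ are Lipschitz in $t$ with values in $C^{n_0}(\Ob)$.

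Any solution of \eqref{cauchy} with $\sup_t\|v\|_k\le\varepsilon_0$ has $\partial_tv$ bounded in $\cH^{k-2}$. By \eqref{pressure}, $u[v]$ is then regular if $k$ is large. A regular solution is a weak solution with $\xi=-\sqrt u\,\nabla p$ and with equality in Definition~\ref{def:weak}(iii). To see this, integrate by parts in $\Omega_t$ and use that $u$ vanishes on $\partial\Omega_t$. Together with \S\ref{sec:data} and Proposition~\ref{prop:exist}, this proves Theorem~\ref{th:main}(i). Part (ii) follows from the next result.

\begin{proposition}\label{prop:unique}
Let $u$ be a regular solution and $\hat u$ a weak solution with $\hat u(0)=u(0)$. Then $\hat u=u$ on $[0,T]$.
\end{proposition}
We use the modulated energy of \cite{Du,Ser} with an added term that penalizes mass outside $\Omega_t$. The weight $\zeta$ in this term is a time-dependent version of the effective potential for Riesz gases; compare Petrache and Serfaty \cite{PS}.

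\begin{proof}
\emph{Step 1: the form $Q_U$.} Let $0<\sigma<1$. Symmetrization and integration by parts give
\[
\int U\cdot\nabla q\,(-\Delta)^\sigma q=-C\iint(q(x)-q(y))^2\,\nabla_{x,y}\cdot\frac{(U(x),U(y))}{|x-y|^{d+2\sigma}}\,dx\,dy=O\big(\|\nabla U\|_\infty\|q\|_{\dot H^\sigma}^2\big).
\]
For $s<0$ we apply this with $\sigma=-s$ and $q=(-\Delta)^sf$. For $s>0$ we write $Q_U(f)=-\int(U\cdot\nabla f+f\nabla\cdot U)(-\Delta)^sf$ and apply it with $q=f$. If $\mathcal O$ is an open ball containing the support of $U$, the result is
\begin{equation}\label{Qbound}
|Q_U(f)|\lesssim\|U\|_{C^2}\big(E(f)+1_{s>0}\|f\|_{L^2(\mathcal O)}^2\big).
\end{equation}
Moreover $Q_U(f)=\frac12\int fC_Uf$ with the symmetric operator
\[
C_Uf:=U\cdot\nabla(-\Delta)^sf-(-\Delta)^s\nabla\cdot(fU).
\]
Its kernel $(U(x)-U(y))\cdot\nabla K(x-y)$ is of the type $\cK$, with finitely many derivatives. By the Fourier expansion used in Lemma~\ref{lem:P}, $C_U$ maps compactly supported $C^{1+s}$ functions to bounded functions in $C^{1-s}_{\rm loc}$, provided $U\in C_c^{n_0-1}$.

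\emph{Step 2: the weight.} Extend $p|_{\Omega_t}$ to a compactly supported function $\tilde p$ that is bounded in $C^{n_0}$, with $\partial_t\tilde p$ bounded in $C^{n_0-1}$. Set $\zeta:=p-\tilde p$ and $\delta:=\operatorname{dist}(\cdot,\Omega_t)$. Since $u\in C^{1+s}(\R^d)$, we have $\zeta\in C^{1-s}(\R^d)$. Also $\zeta=0$ on $\overline{\Omega_t}$.

Let $x_0\in\partial\Omega_t$ have outer normal $e$. Rescaling and dominated convergence give, uniformly in $(t,x_0)$ as $\delta\searrow0$,
\[
\delta^{1+s}\partial_e^2p(x_0+\delta e)\to|\nabla g(x_0)|^a\int_{y\cdot e<0}\partial_e^2K(e-y)\,|y\cdot e|^a\,dy .
\]
Tangential derivatives integrate to zero here. So $\partial_e^2K$ can be replaced by $\Delta K=2a(d+2s)c_s|z|^{-d-2a}$, which has the sign of $-s$. Thus
\[
\partial_e^2\zeta=-s\chi\,\delta^{-1-s}(1+o(1)),\qquad\chi=\chi(t,x_0)\sim1 .
\]
We integrate from $0$ if $s<0$, using $\partial_e\zeta(x_0)=0$, and from a fixed small distance if $s>0$. In both cases $\partial_e\zeta=\chi\delta^{-s}(1+o(1))$. Hence $\zeta\gtrsim\delta^{1-s}$ for $\delta\le\delta_0$.

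Now subtract from $\tilde p$ a large multiple of a smooth non-negative function that vanishes near $\overline{\Omega_t}$ and equals $1$ where $\delta\ge\delta_0$. Then $\zeta\gtrsim\min\{\delta,1\}^{1-s}$ on $\R^d$.

The field $U:=-\nabla\tilde p$ is compactly supported, and $\partial_tu+\nabla\cdot(uU)=0$. With $D_t:=\partial_t+U\cdot\nabla$ this gives $D_tp=C_Uu$. By Step~1, $D_t\zeta$ is bounded and locally $C^{1-s}$, uniformly in $t$. It vanishes in $\Omega_t$. Therefore
\begin{equation}\label{Dzeta}
|D_t\zeta|\lesssim\min\{\delta,1\}^{1-s}\lesssim\zeta .
\end{equation}

\emph{Step 3: Gronwall's inequality.} Let $f:=\hat u-u$ and
\[
H:=E(\hat u)-E(u)-\int\tilde pf=E(f)+\int\zeta\hat u\ \ge0 .
\]
We test both continuity equations with $\tilde p$. This is allowed because $\tilde p$ is constant outside a compact set and the masses are constant. Using the energy inequality for $\hat u$ and the energy identity for $u$, we get for a.e.\ $t$
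\begin{align*}
H(t)&\le\int_0^t\!\!\int\big(-|\xi|^2+\sqrt{\hat u}\,\xi\cdot U-f\partial_t\tilde p\big)\\
&=\int_0^t\Big(-\int|\xi-\sqrt{\hat u}\,U|^2+Q_U(\hat u)+\int\big(\hat u|U|^2-f\partial_t\tilde p\big)\Big).
\end{align*}
The second line uses Definition~\ref{def:weak}(ii) and the fact that $U$ is a gradient. We insert
\[
Q_U(\hat u)=Q_U(f)+\int fD_tp-\int u|U|^2\qquad\text{and}\qquad|U|^2-\partial_t\tilde p=-D_t\tilde p .
\]
Since $uD_t\zeta=0$, this gives
\[
H(t)\le\int_0^t\Big(Q_U(f)+\int\hat u\,D_t\zeta\Big).
\]
If $s>0$, we also need $\|f\|^2_{L^2(\mathcal O)}\lesssim H$. Enlarge $\mathcal O$ so that it contains a fixed unit ball $\mathcal O'$ on which $\delta\ge1$. Then $(\int_{\mathcal O'}f)^2\lesssim\int\zeta\hat u$, and the fractional Poincar\'e inequality gives the claim. By \eqref{Qbound} and \eqref{Dzeta} we conclude that $H(t)\lesssim\int_0^tH$. Hence $H=0$ and $f=0$.
\end{proof}

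\subsection{Analyticity of the free boundary}
\begin{proof}[Proof of Theorem~\ref{th:main}(iii)]
We use the parameter trick of Angenent \cite{An} and Koch \cite{Ko}. Let $s>0$, so that $\bar a=a$. Denote by $F_\eta$ the map $F$ for $\Phi=\eta\cdot x$. It is affine in $\eta\in\R^d$. Set
\[
\mathbb E_0:=L^2(0,1;\cH^{k-a/2}),\qquad\mathbb E_1:=H^1(0,1;\cH^{k-a/2})\cap L^2(0,1;\cH^{k+a/2})\subset C([0,1];\cH^k).
\]
Proposition~\ref{prop:hier}, applied to $F_0'(0)$ at level $j_*$, gives the maximal-regularity estimate
\[
\|\varphi\|_{\mathbb E_1}\lesssim\|\partial_t\varphi-F_0'(0)\varphi\|_{\mathbb E_0}+\|\varphi(0)\|_k .
\]
For smooth data the linear problem is solved by the approximation used in Proposition~\ref{prop:exist}. So $\varphi\mapsto(\partial_t\varphi-F_0'(0)\varphi,\varphi(0))$ is an isomorphism from $\mathbb E_1$ onto $\mathbb E_0\times\cH^k$.

The formulas for $F_\eta$ and its coefficients, written on $\Ob$, make sense for small complex $v$ if we read $K(z)$ as $c_s(z\cdot z)^{-d/2-s}$. They are holomorphic along complex lines in $C^\infty(\Ob)$, so \eqref{Fprime} persists. The proof of \eqref{small} did not use that $v$ is real. Hence
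\[
\|F_\eta(v)-F_\eta(0)\|_{\mathbb E_0}\lesssim\|v\|_{\mathbb E_1}
\]
for smooth $v$ in a small ball of the complexification of $\mathbb E_1$. By Cauchy's estimates and density, this map extends holomorphically to a smaller ball.

The analytic implicit function theorem now solves
\[
\partial_tv-\tau\big(F_\eta(v)-F_\eta(0)\big)=f,\qquad v(0)=v_0,
\]
for $(\tau,\eta,f,v_0)$ near $(1,0,0,0)$. The solution $v\in\mathbb E_1$ is small and depends analytically on these data. We take $f=\tau1_{t<T}F_\eta(0)$, which is small in $\mathbb E_0$ if $T$ is small. This gives functions $v_{\tau,\eta}$, analytic in $(\tau,\eta)$, with $\partial_tv_{\tau,\eta}=\tau F_\eta(v_{\tau,\eta})$ on $(0,T)$.

For real parameters, a rescaling of time and a uniform translation turn $u[v_{\tau,\eta}]$ into a regular solution of \eqref{eq} with data $u_0$. By Proposition~\ref{prop:unique},
\[
u[v_{\tau,\eta}(t)](x)=u(\tau t,x+\tau t\eta)\qquad\text{if }t,\tau t<T .
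\]
Fix $0<t_0<T$ and $x_0\in\partial\Omega$. For $\eta\perp N(x_0)$, the analytic map
\[
(\tau,\eta)\mapsto\big(\tau t_0,\ x_0+v_{\tau,\eta}(t_0,x_0)N(x_0)+\tau t_0\eta\big)
\]
takes values in $\Gamma$. It has rank $d$ at $(1,0)$, as one sees by projecting along $N(x_0)$. So it parametrizes $\Gamma$ near $(t_0,X(t_0,x_0))$. Decreasing $T$ slightly completes the proof.
\end{proof}

\subsection{Global solutions}\label{sec:global}
\begin{proof}[Proof of Theorem~\ref{th:global}]
The substitution $u(t,x)=\varrho^{-d}\tilde u(\kappa^{-1}\log\varrho,\,x/\varrho)$ turns \eqref{eq} into the same equation with $\Phi=\frac\kappa2|x|^2$. We work in the new variables. For $v=0$ the pressure is constant in $\Omega$, so $F(0)=0$ and $F'(0)=-B_0A$.

Let $v$ be a smooth solution with $\|v\|_k\le\varepsilon_0$. The mass of $u[v]$ equals that of $u[0]$. The derivative of the mass in the direction $\varphi$ is $a\langle\omega h^sJ,\varphi\rangle$, and $\omega h^sJ=1+O(\varepsilon_0)$ along the segment from $0$ to $v$. Hence $|\langle v,1\rangle|\lesssim\varepsilon_0\|v\|_0$.

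The kernel of $B_0$ consists of the constants, and $A$ commutes with $B_0$ by Lemma~\ref{lem:P}(iii). So for small $\varepsilon_0$
\[
\langle B_0Av,v\rangle\sim\|B_0^{1/2}v\|^2_{s/2}\gtrsim\|v\|_{a/2}^2 .
\]
By \eqref{small} with $m=-\frac a2$, we have $|\langle F(v)-F'(0)v,v\rangle|\lesssim\varepsilon_0\|v\|^2_{a/2}$. After decreasing $\varepsilon_0$ we obtain $\frac d{dt}\|v\|_0^2\le-2\gamma_0\|v\|_0^2$ for some $\gamma_0>0$. From \eqref{energy} and interpolation,
\[
\frac d{dt}(v,v)_j\le-3\gamma_0(v,v)_j+C_j\|v\|_0^2 .
\]
Thus $\|v(t)\|_{m_j}\lesssim e^{-\gamma_0(t-T)}\|v(T)\|_{m_j}$ for $t\ge T$, as long as $\|v\|_k\le\varepsilon_0$.

For $j=j_*$ this gives $\|v(t)\|_k\lesssim\|v_0\|_k$. So for small data Proposition~\ref{prop:exist} can be iterated for all time, and all norms decay exponentially. In the original time variable this decay is algebraic. The solution is regular on every finite interval, so it is unique by Proposition~\ref{prop:unique}. At each time it is a rescaling of some $u[v]$ with $\|v\|_k$ small. Restarting the proof of Theorem~\ref{th:main}(iii) at that time shows that the free boundary is analytic for all $t>0$.
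\end{proof}

\appendix
\section{Proofs of auxiliary results}\label{app}
Estimates like Lemma~\ref{lem:norms}(i) are familiar from the local equations; compare \cite{Ko,GKO,Sei}.

\begin{proof}[Proof of Lemma~\ref{lem:norms}(i)]
Near $\partial\Omega$ we use coordinates $(x',x_d)$ with $x_d=w$ and with $x'$ constant along the gradient lines of $w$.

\emph{Regularity.} Let $B\varphi=f\in C^\infty(\Ob)$ in the weak sense. Then $\varphi$ is smooth in $\Omega$. Difference quotients show that all $x'$-derivatives of $\varphi$ lie locally in the form domain. The equation reads $\partial_d(x_d^aJ_1\partial_d\varphi)=x_d^{a-1}\Psi$, with zero flux at $x_d=0$. Here $J_1>0$ is smooth, and $\Psi$ is a smooth combination of $f$, $\varphi$, and $x'$-derivatives of $\varphi$. Hence
\[
J_1\partial_d\varphi=\int_0^1\sigma^{a-1}\Psi(x',\sigma x_d)\,d\sigma .
\]
This average is bounded on $L^2(x_d^{a-1}dx)$, and so are the averages obtained by differentiating it. By induction on the number of $x_d$-derivatives, all derivatives of $\varphi$ lie in $L^2(\mu)$. So $B^{-1}$ preserves $C^\infty(\Ob)$, and $C^\infty(\Ob)$ is dense in every $\cH^m$.

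\emph{Estimates.} Leibniz' rule gives $[B\varphi]_m\lesssim[\varphi]_{m+1}$. It remains to prove, for smooth $\varphi$, that
\[
[\varphi]_{m+1}\lesssim I:=[B\varphi]_m+[\varphi]_m .
\]
Note that $\|w\nabla^{m+1}\varphi\|_0\lesssim I$. For $m\ge1$ this holds by definition, and for $m=0$ it follows from the quadratic form.

In a boundary chart, $-|\nabla w|^{-2}B_0$ equals $x_d\mathcal L+a\partial_d$ plus $x_d$ times a first-order operator. Here $\mathcal L=\partial_d^2+\sum_{i,j<d}q^{ij}\partial_i\partial_j$ is elliptic. For $b\ge a$ and $\psi$ supported in the chart, integration by parts gives
\[
\int(x_d\mathcal L\psi+b\partial_d\psi)\,\partial_d\psi\,x_d^{a-1}=\int\Big(\big(b-\tfrac a2\big)(\partial_d\psi)^2+\tfrac a2\sum q^{ij}\partial_i\psi\partial_j\psi+O(x_d|\nabla\psi|^2)\Big)x_d^{a-1}.
\]
So $\|\nabla\psi\|_0\lesssim\|x_d\mathcal L\psi+b\partial_d\psi\|_0$ if the chart is thin.

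We apply this to a cut-off of $\partial^\alpha\varphi$, with $|\alpha|=m$ and $b=a+\alpha_d$. All commutator terms are bounded by $I$, except $\alpha_d\sum q^{ij}\partial_i\partial_j\partial^{\alpha-e_d}\varphi$. That term consists of first derivatives of functions $\partial^{\alpha'}\varphi$ with $|\alpha'|=m$ and $\alpha'_d=\alpha_d-1$. Induction on $\alpha_d$ with nested cut-offs, together with interior estimates, gives $\|\nabla^{m+1}\varphi\|_0\lesssim I$.

Interior estimates on Whitney balls give $\|w^j\nabla^2\psi\|_0\lesssim\|w^j\Delta\psi\|_0+\|w^{j-1}\nabla\psi\|_0$. We use this for $\psi=\partial^\alpha\varphi$ with $|\alpha|=m+j-1$. Then $w\Delta\psi+\partial^\alpha B\varphi$ contains only derivatives of $\varphi$ of order at most $m+j$. Induction on $j=1,\dots,m+1$ yields $\|w^j\nabla^{m+1+j}\varphi\|_0\lesssim I$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:norms}(ii)]
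Let $\sigma:=|s|$ and $\delta:=\min\{\operatorname{dist}(\cdot,\partial\Omega),1\}$. Set
\[
Y_0:=L^2(\R^d,\delta^{-\sigma}),\qquad Y_1:=H^1(\R^d,\delta^{1-\sigma}).
\]
Both weights belong to the Muckenhoupt class $A_2$. For such weights, complex interpolation gives $[L^2(\rho_0),H^1(\rho_1)]_\sigma=H^\sigma(\rho_0^{1-\sigma}\rho_1^\sigma)$; see \cite{SSV}. Thus $[Y_0,Y_1]_\sigma=H^\sigma(\R^d)$. Also $[\cH^0,\cH^{1/2}]_\sigma=\cH^{\sigma/2}$. Reflection across $\partial\Omega$ gives extension operators, from either side, that are bounded on $Y_0$ and on $Y_1$.

Let $s<0$. By Hardy's inequality, $\cH^0$ and $\cH^{1/2}$ are the restrictions of $Y_0$ and $Y_1$ to $\Omega$. So $\cH^{-s/2}=H^{-s}(\Omega)$, and the claim follows by duality.

Let $s>0$. We use Hardy's inequalities
\[
\int w^{s-1}\varphi^2\lesssim\|\varphi\|_{1/2}^2\qquad\text{and}\qquad\int w^{-1-s}f^2\lesssim\|f\|_{Y_1}^2\quad\text{if }\operatorname{supp}f\subset\Ob .
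\]
They show that $\varphi\mapsto w^s\varphi$ is an isomorphism from $\cH^0$ and $\cH^{1/2}$ onto the subspaces of $Y_0$ and $Y_1$ of functions supported in $\Ob$. Subtracting from $f$ the extension of $f|_{\R^d\setminus\Ob}$ defines a common projection onto these subspaces. The claim follows by interpolation.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:S}]
(i) For $0\le i\le|\alpha|/2$, Lemma~\ref{lem:norms} gives
\[
\|w^i\partial^\alpha f\|_\infty\lesssim\|w^i\partial^\alpha f\|_{W^{d,1}}\lesssim[f]_{|\alpha|-i+d}\lesssim\lambda^{|\alpha|-i+d}.
\]
Combining the cases $i=0$ and $i=\lfloor|\alpha|/2\rfloor$ proves the claim.

(ii) We use a partition of unity on $\Ob\times\Ob$. Away from the diagonal, take $(f(x)-f(y))(x-y)/|x-y|^2$. Near the diagonal, use a chart with convex image, in which $w=x_d$ if the chart meets $\partial\Omega$. There take $\int_0^1\nabla f(\sigma x+(1-\sigma)y)\,d\sigma$, multiplied by the smooth matrix that converts differences of coordinates. In a boundary chart $r_\lambda$ is concave, so
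\[
r_\lambda(\sigma x+(1-\sigma)y)\ge\max\{\sigma r_\lambda(x),(1-\sigma)r_\lambda(y)\}.
\]
Each $x$-derivative of the integrand brings a factor $\sigma$, and each $y$-derivative a factor $1-\sigma$. This gives the required bounds. In an interior chart $r_\lambda\sim\lambda^{-1/2}$, and the bounds are immediate.

(iii) By duality and interpolation we may assume $m\in\N_0$. A term in $[f\varphi]_m$ has the form $w^j\partial^\beta f\,\partial^\gamma\varphi$, with $j\le m$ and $|\beta|+|\gamma|\le m+j$. Put
\[
i:=\min\{j,\lfloor|\beta|/2\rfloor\},\qquad l:=\max\{|\gamma|-j+i,\lceil|\gamma|/2\rceil\}.
\]
Then $|\partial^\beta f|\lesssim\lambda^{|\beta|-i}w^{-i}$ and $\|w^{j-i}\partial^\gamma\varphi\|_0\lesssim[\varphi]_l$. Also $l\le m$ and $|\beta|-i+l\le m+1$. So the term is $\lesssim\lambda^{m+1-l}\|\varphi\|_l\le\lambda\|\varphi\|_{m,\lambda}$.

(iv) Expand $c=\sum_{i,j}e_i(x)e_j(y)c_{ij}(z)$, so that $P[c]=\sum_{i,j}e_iP[c_{ij}]e_j$. The operator $B^M$ is a smooth combination of terms $w^q\partial^\alpha$ with $q\le M$ and $|\alpha|\le M+q$. Hence $|B_x^MB_y^{M'}\partial_z^\gamma c|\lesssim\lambda^{M+M'}$, and for all $l$ and $M$
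\[
\|c_{ij}\|_{C^l}\lesssim(1+\beta_i/\lambda)^{-M}(1+\beta_j/\lambda)^{-M}.
\]
By Lemma~\ref{lem:P}(ii), $\|P[c_{ij}]\varphi\|_{m,\lambda}\lesssim\lambda\|c_{ij}\|_{C^l}\|\varphi\|_{m+s,\lambda}$ for some $l$ depending on $m$.

By (i), $e_i\in\beta_i^{d+1}S_{\lambda+\beta_i}$. We apply (iii) at frequency $\lambda+\beta_i$ and compare the norms at the two frequencies. This shows that multiplication by $e_i$ has norm $\lesssim\beta_i^{d+1}(\lambda+\beta_i)(1+\beta_i/\lambda)^{|m|}$ with respect to $\|\cdot\|_{m,\lambda}$. Take $M$ large. Since $\sum\beta_i^{-2d}<\infty$, each of the two sums is $\lesssim\lambda^{3d+2}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} S. Angenent, Analyticity of the interface of the porous media equation after the waiting time, \emph{Proc. Amer. Math. Soc.} 102 (1988).
\bibitem{BIK} P. Biler, C. Imbert, G. Karch, The nonlocal porous medium equation: Barenblatt profiles and other weak solutions, \emph{Arch. Ration. Mech. Anal.} 215 (2015).
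\bibitem{BKM} P. Biler, G. Karch, R. Monneau, Nonlinear diffusion of dislocation density and self-similar solutions, \emph{Comm. Math. Phys.} 294 (2010).
\bibitem{CSV} L. Caffarelli, F. Soria, J. L. V\'azquez, Regularity of solutions of the fractional porous medium flow, \emph{J. Eur. Math. Soc.} 15 (2013).
\bibitem{CV} L. Caffarelli, J. L. V\'azquez, Nonlinear porous medium flow with fractional potential pressure, \emph{Arch. Ration. Mech. Anal.} 202 (2011).
\bibitem{CJ} Y.-P. Choi, I.-J. Jeong, Classical solutions for fractional porous medium flow, \emph{Nonlinear Anal.} 210 (2021).
\bibitem{DH} P. Daskalopoulos, R. Hamilton, Regularity of the free boundary for the porous medium equation, \emph{J. Amer. Math. Soc.} 11 (1998).
\bibitem{DLST} N. De Nitti, S. Lisini, A. Segatti, R. Taranets, Existence and finite speed of propagation of solutions for a multi-dimensional fractional thin-film equation, arXiv:2404.03633.
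\bibitem{Du} M. Duerinckx, Mean-field limits for some Riesz interaction gradient flows, \emph{SIAM J. Math. Anal.} 48 (2016).
\bibitem{Dy} B. Dyda, Fractional calculus for power functions and eigenvalues of the fractional Laplacian, \emph{Fract. Calc. Appl. Anal.} 15 (2012).
\bibitem{DKK} B. Dyda, A. Kuznetsov, M. Kwa\'snicki, Fractional Laplace operator and Meijer G-function, \emph{Constr. Approx.} 45 (2017).
\bibitem{GKO} L. Giacomelli, H. Kn\"upfer, F. Otto, Smooth zero-contact-angle solutions to a thin-film equation around the steady state, \emph{J. Differential Equations} 245 (2008).
\bibitem{GP} M. V. Gnann, M. Petrache, The Navier-slip thin-film equation for 3D fluid films: existence and uniqueness, \emph{J. Differential Equations} 265 (2018); arXiv:1710.09903.
\bibitem{Gr} G. Grubb, Fractional Laplacians on domains, a development of H\"ormander's theory of $\mu$-transmission pseudodifferential operators, \emph{Adv. Math.} 268 (2015).
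\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators}, Vols.\ I and III, Springer.
\bibitem{IM} C. Imbert, A. Mellet, Existence of solutions for a higher order non-local equation appearing in crack dynamics, \emph{Nonlinearity} 24 (2011).
\bibitem{JQWZ} N. Jiang, Z. Qiao, J. Wu, J. Zhang, Quantitative mean-field limits for repulsive Coulomb flows at bounded density and Riesz weak--strong stability, arXiv:2608.16655.
\bibitem{Jo} D. John, On uniqueness of weak solutions for the thin-film equation, \emph{J. Differential Equations} 259 (2015).
\bibitem{Ko} H. Koch, \emph{Non-Euclidean Singular Integrals and the Porous Medium Equation}, Habilitation thesis, Heidelberg, 1999.
\bibitem{Li} S. Lisini, Fractional higher order thin film equation with linear mobility: gradient flow approach, \emph{Calc. Var. Partial Differential Equations} (2024).
\bibitem{Me} Y. Meyer, Remarques sur un th\'eor\`eme de J.-M. Bony, \emph{Rend. Circ. Mat. Palermo} (2), Suppl.\ 1 (1981).
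\bibitem{PS} M. Petrache, S. Serfaty, Next order asymptotics and renormalized energy for Riesz interactions, \emph{J. Inst. Math. Jussieu} 16 (2017).
\bibitem{SV} A. Segatti, J. L. V\'azquez, On a fractional thin film equation, \emph{Adv. Nonlinear Anal.} 9 (2020).
\bibitem{Sei} C. Seis, The thin-film equation close to self-similarity, \emph{Anal. PDE} 11 (2018).
\bibitem{Ser} S. Serfaty, Mean field limit for Coulomb-type flows, \emph{Duke Math. J.} 169 (2020).
\bibitem{SSV} W. Sickel, L. Skrzypczak, J. Vyb\'iral, Complex interpolation of weighted Besov and Lizorkin--Triebel spaces, \emph{Acta Math. Sin. (Engl. Ser.)} 30 (2014).
\bibitem{Ta} R. Tarhini, Study of a family of higher order nonlocal degenerate parabolic equations: from the porous medium equation to the thin film equation, \emph{J. Differential Equations} 259 (2015).
\end{thebibliography}
\end{document}
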